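\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath, amssymb}

\def\tri{\mathcal{T}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\newcommand{\sat}[1]{\langle #1\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\numberwithin{equation}{section}

\begin{document}

\title{Heegaard Genus and Minimal Triangulations of 3--Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every triangulation of a closed, orientable, irreducible 3--manifold of Heegaard genus $g$ has at least $3g-3$ tetrahedra, with the single exception of the quaternionic space $S^3/Q_8$. The bound is attained for every $g\ge 2$. It determines the complexity of a two-parameter family of Seifert fibred spaces with arbitrarily many exceptional fibres, confirming a conjecture of Martelli and Petronio for these manifolds.
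\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Introduction}

The complexity $c(M)$ of a closed, orientable, connected, irreducible 3--manifold $M$ is the least number of tetrahedra from which $M$ can be assembled by pairing faces. Apart from $S^3$, $\R P^3$ and $L(3,1)$, it is also the least number of true vertices in an almost simple spine of $M$ \cite{Mat1990}. To compute it for infinitely many manifolds, one needs a lower bound that is sharp. The first such bound for closed manifolds was obtained by Jaco, Rubinstein and Tillmann from $\Z_2$--cohomology \cite{JRT}, and they passed it on to further manifolds using double covers \cite{JRT-cov}. The method was developed in \cite{JRT-norm, JRST} and recently extended to $\Z_3$--classes by Hobkirk and Spreer \cite{HS}. The bounds of Lackenby and Purcell \cite{LP} apply more widely, but are only correct up to a multiplicative constant.

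This paper determines the optimal lower bound for complexity in terms of the Heegaard genus $g(M)$. Thickening the 1--skeleton of a one-vertex triangulation gives the classical estimate $c(M)\ge g(M)-1$, and I know of no general improvement in the literature. For simplicial complexes, Murai and Novik \cite{MN} have a sharp inequality between face numbers and the rank of the fundamental group, but it does not apply to triangulations with a single vertex.

The argument runs as follows. If two sides of a face already lie in a handlebody, then the third side can be added without raising the genus. We therefore build up the 1--skeleton of a minimal triangulation one handle at a time, adding after each handle all the edges that come for free. A count of tetrahedra, corrected by the number of complementary regions, goes up by at least two with each handle. It goes up by exactly two only if the new part is a thin $I$--bundle, and the main work is to show that these steps can always be avoided. An innermost unavoidable one would produce a short cycle in the vertex link, and from that cycle a spine with too few vertices. No hypothesis on the homology or the geometry of $M$ is involved.

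\begin{theorem}\label{thm:main}
Let $M$ be a closed, orientable, connected, irreducible 3--manifold other than $S^3/Q_8$. Then
$$c(M)\ge 3\,g(M)-3.$$
\end{theorem}

The exception has genus two and complexity two. Equality holds in genus two for $S^3/Q_{12}$, which has complexity three \cite{JRT-cov}. For the higher genera, let $M(k,e)$ be the Seifert fibred space over the sphere which has $k$ exceptional fibres, all of order two, and Euler number $e\in \frac k2+\Z$.

\begin{corollary}\label{cor:seifert}
If $k\ge 4$ and $|e|\le \frac k2-1$, then $M(k,e)$ has complexity $3k-6$ and Heegaard genus $k-1$.
\end{corollary}

Martelli and Petronio \cite{MP-geom} gave an upper bound for the complexity of Seifert fibred spaces and conjectured that, outside an explicit exceptional family, it is the true value. Corollary~\ref{cor:seifert} proves this for the manifolds listed; other Seifert fibred spaces are not treated here. To my knowledge, the closed, irreducible manifolds in all previously published families of known complexity have bounded Heegaard genus.

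Theorem~\ref{thm:main} and Corollary~\ref{cor:seifert} together solve three extremal problems.

\begin{corollary}\label{cor:extremal}
Let $n\ge 3$. Among closed, orientable, connected, irreducible 3--manifolds that can be triangulated with at most $n$ tetrahedra, the Heegaard genus, the rank of $\pi_1(M)$ and the dimension of $H_1(M;\Z_2)$ all have maximum $\lfloor n/3\rfloor+1$.
\end{corollary}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Cutting and puncturing}
\label{sec:cutting}

There is nothing to prove in Theorem~\ref{thm:main} if $g(M)\le 1$. So from now on $M$ is closed, orientable, connected and irreducible with $g(M)\ge 2$, and $\tri$ is a minimal triangulation of $M$ with $T$ tetrahedra. Terminology for triangulations follows \cite{JR, JRT}. We use three known facts.

\begin{enumerate}
\item[(F1)] $\tri$ has one vertex, and hence $T+1$ edges. It is 0--efficient: the only normal sphere is the vertex link \cite[Theorem~6.1]{JR}.
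\item[(F2)] No face of $\tri$ is a cone or a dunce hat (\cite[Corollary~5.4]{JR} and \cite[Lemma~7]{JRT}). That is, if two sides of a face are the same edge, then they point the same way around the face.
\item[(F3)] Every almost simple spine of $M$ has at least $T$ true vertices \cite{Mat1990}.
\end{enumerate}

The sides of a face and the edges of a tetrahedron are always counted with multiplicity. Let $L$ be the vertex link, a triangulated sphere. Its vertices are the \emph{ends} of the edges of $\tri$, and $\bar\alpha$ denotes the end opposite to $\alpha$. Its edges are the \emph{corners} of the faces of $\tri$. By (F2), each corner joins two different ends. The \emph{ring} of an edge $x$ is the cyclic sequence of tetrahedra and faces met on going once around $x$. It can be read off in $L$ at either end of $x$.

The following lemma uses a standard device: add a disc to a spine and then puncture a different cell. Martelli and Petronio use it in the same way to restrict short loops in \cite{MP-9}.

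\begin{lemma}\label{lem:cycles}
\begin{enumerate}
\item Let $\Gamma$ be a cycle of length $k$ in $L$ which passes through ends of $k$ distinct edges and along corners of $k$ distinct faces. If $\beta$ is a vertex of $\Gamma$, then $\Gamma$ cuts the ring at $\beta$ into two arcs. The arc on the side of $\Gamma$ not containing $\bar\beta$ meets at most $k-2$ distinct tetrahedra. In particular, $k\neq 2$.
\item Suppose that each of two distinct faces $f,f'$ has exactly two sides on the edge with ends $\alpha,\bar\alpha$, so that each has a corner joining $\alpha$ to $\bar\alpha$. These two corners cut the ring at $\alpha$ into two arcs. Each arc contains a further occurrence of $f$ or $f'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P$ be the special spine dual to $\tri$. It has $T$ true vertices, and its complement is an open cone on $L$. The cone on a cycle in $L$ is a disc $D$ attached to $P$, and $M\setminus(P\cup D)$ consists of two open balls, one for each side of the cycle. The curve $\partial D$ runs along a chord of the 2--cell dual to an edge whenever the cycle passes through an end of that edge. It crosses the 1--cell dual to a face whenever the cycle uses a corner of that face.

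(1) Here $\partial D$ is embedded in $P$, so $P\cup D$ is a simple polyhedron with $T+k$ true vertices. The 2--cell dual to the edge with end $\beta$ is cut into two pieces by one chord, and the pieces correspond to the two arcs. On the side of the cell facing $\beta$, the pieces meet different balls. On the other side, both meet the ball containing $\bar\beta$. So the piece given by the arc in the statement separates the two balls, and removing its interior leaves an almost simple spine of $M$.

The removal destroys the two true vertices at the ends of the chord. It also destroys the $j$ true vertices dual to the tetrahedra in the arc. By (F3), $T+k-2-j\ge T$. The last assertion holds because $j\ge 1$.

(2) Use the cycle formed by the two corners. Now $\partial D$ runs along two chords of the same 2--cell, and their endpoints are the four occurrences of $f$ and $f'$ in the ring. If one of the arcs contains no further occurrence, then the chords can be drawn disjointly, and $P\cup D$ is simple with $T+2$ true vertices.

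The chords cut the cell into three pieces. Each piece has both new true vertices and at least one old one on its boundary. On crossing a chord, the adjacent ball changes on exactly one side of the cell, so one of the pieces separates the two balls. Removing it contradicts (F3).
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Saturating and counting}
\label{sec:saturating}

Call a set $R$ of edges \emph{saturated} if no face has exactly two sides in $R$. The smallest saturated set containing given edges $e_1,\dots,e_n$ is written $\sat{e_1,\dots,e_n}$. It is obtained by repeatedly adding the third side of a face with two sides already present.

\begin{lemma}\label{lem:seeds}
If $\sat{e_1,\dots,e_n}$ contains all edges, then $g(M)\le n$.
\end{lemma}

\begin{proof}
Each edge other than $e_1,\dots,e_n$ is added by means of a face which runs over it once, and otherwise only over earlier edges. Let $K$ be the union of the 1--skeleton and these faces. Collapsing the faces in reverse order takes $K$ to $e_1\cup\dots\cup e_n$, so a regular neighbourhood of $K$ is a handlebody of genus at most $n$. Its complement is a regular neighbourhood of the graph dual to the remaining faces, so it is also a handlebody.
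\end{proof}

Let $R$ be saturated. An \emph{$R$--face} is a face with all its sides in $R$. A \emph{band} is a face with exactly one side in $R$, and its \emph{tip} is the corner opposite that side. A tetrahedron is \emph{full} if all its edges are in $R$. It is a \emph{cap} if it has exactly one $R$--face, its \emph{base}. The three remaining edges of a cap are its \emph{legs}. They are not in $R$, and they meet at the \emph{apex}, where the other three faces have their tips. A tetrahedron that is neither full nor a cap has no $R$--face, and has at least four edges outside $R$.

Form a graph whose nodes are the tetrahedra that are not full and whose arcs are the faces that are not $R$--faces. Its components are the \emph{chambers} of $R$. The ring of an edge outside $R$ lies in a single chamber. If there is an $R$--face, then every chamber contains a cap. Define
$$\Phi(R)=\#\{\text{full tetrahedra}\}+\#\{\text{caps}\}-2\,\#\{\text{chambers}\}.$$
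Thus $\Phi(\emptyset)=-2$, and $\Phi(R)=T$ when $R$ contains all edges.

The $R$--faces in the ring of an edge of $R$ cut that ring into arcs. Each arc is either a single full tetrahedron or is contained in a chamber. In the second case we call it a \emph{sector}. A sector starts at the base of a cap and ends at the base of a cap, so the sectors in a chamber pair up the sides of the bases of its caps. Orient each base as part of the boundary of its cap. Since $M$ is oriented, paired sides have opposite directions. By (F2), two sides of the base of one cap are never paired with each other. Hence:
\begin{equation}\label{eq:sector}
\text{the two ends of a sector lie in different caps.}
\end{equation}

Now let $e\notin R$, and let $R'$ be the smallest saturated set containing $R$ and $e$. Edges of $R'\setminus R$, and $R'$--faces that are not $R$--faces, are called \emph{new}. A \emph{new cap} is a cap of $R'$ whose base is new. Let $C$ be the chamber of $R$ containing the ring of $e$. Every new edge is reached from $e$ through faces that are not $R$--faces, so its ring also lies in $C$. The other chambers are therefore unaffected.

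Let $C_1,\dots,C_m$ be the chambers of $R'$ contained in $C$, where $m\ge 0$, and let $n_i$ be the number of new caps in $C_i$. Let $q$ be the number of tetrahedra that are full for $R'$, but neither full nor caps for $R$.

\begin{lemma}\label{lem:count}
If there is a new face, then $n_i\ge 2$ for each $i$, and
$$\Phi(R')-\Phi(R)=2+q+\sum_{i=1}^m(n_i-2)\ge 2.$$
\end{lemma}

\begin{proof}
The equation is immediate from the definition of $\Phi$. Since $C$ is connected and contains a new face, each $C_i$ contains a tetrahedron with a new face, that is, a new cap. Its base has a side on a new edge. The sector starting at that side ends at a new cap in $C_i$, which is a different one by \eqref{eq:sector}.
\end{proof}

Consider the equivalence relation on the edges outside $R$ generated by lying in a common band. Its classes are called \emph{sheets}. The set $R'$ depends only on the sheet containing $e$. The three legs of a cap lie in one sheet, and we call such a sheet \emph{capped}. If $e$ lies in a capped sheet, then there is a new face, and the sheet is called \emph{thin} if $\Phi(R')-\Phi(R)=2$. By Lemma~\ref{lem:count}, this means that $q=0$ and all $n_i=2$.

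In the next two lemmas, bands are taken with respect to $R$, sectors are taken with respect to $R'$, and caps of $R$ are called \emph{old}.

\begin{lemma}\label{lem:thin}
Let $e$ lie in a thin sheet $\sigma$. Then $R'=R\cup\sigma$, all new faces are bands, and $m\ge 1$. For each $i$, the bases $f,f'$ of the two new caps in $C_i$ are distinct faces, and the sectors in $C_i$ join them along their new sides to form an annulus $A_i$. If the tip of $f$ joins $\alpha$ to $\beta$, then the tip of $f'$ joins $\bar\alpha$ to $\bar\beta$.
\end{lemma}

\begin{proof}
Since $q=0$, every tetrahedron that becomes full is an old cap, and its new faces are bands. So a new face that is not a band is the base of a new cap on both sides. By \eqref{eq:sector}, the sectors in $C_i$ match the new sides of one new base with those of the other, so the two bases have equally many new sides. Hence, if the ring of a new edge contains an $R'$--face with three new sides, then the next $R'$--face in the ring also has three new sides, and so do all the others.

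Every edge of $\sigma$ lies in a band, and that band is an $R'$--face. It follows that all $R'$--faces with a side in $\sigma$ are bands. So $R\cup\sigma$ is saturated, $R'=R\cup \sigma$, and all new faces are bands.

Suppose that $m=0$. Then all tetrahedra in $C$ are old caps, and their triangles at the apexes form a closed subsurface of $L$. This is impossible, because $L$ is connected and also contains the triangles at the other vertices of these caps.

Suppose that $f=f'$. Then all sectors leaving either side of $f$ at a new edge return to $f$, so $f$ is the only $R'$--face in the rings of its new sides. These sides then make up all of $\sigma$, and no tetrahedron in their rings is full. This contradicts the assumption that $\sigma$ is capped.

There are two ways to match the new sides of $f$ with those of $f'$ while reversing directions. One of them gives the annulus in the statement. The other matches tip with tip, so that the two tips join the same pair of ends. If these ends belong to different edges, this contradicts Lemma~\ref{lem:cycles}(1). If they belong to the same edge, it contradicts Lemma~\ref{lem:cycles}(2), since no $R'$--face occurs in the interior of a sector.
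\end{proof}

We record what the ring of an edge $x$ in a thin sheet looks like. Each occurrence of a new face in the ring \emph{points} to one end of $x$, namely the end at its tip. The two faces bounding a sector point to opposite ends, by Lemma~\ref{lem:thin}. Between consecutive sectors there is a possibly empty \emph{run} of old caps having $x$ as a leg. All faces in or bounding a run point to the same end, where these caps have their apexes. Therefore:
\begin{equation}\label{eq:even}
\text{the ring of each edge in a thin sheet contains an even number of sectors.}
\end{equation}
We say that $A_i$ \emph{joins} the edges containing the two new sides of $f$. It contributes one sector to the ring of each, or two sectors to one ring if these edges coincide.

\begin{lemma}\label{lem:two}
If $e$ lies in a thin sheet $\sigma$, then at least two of $C_1,\dots,C_m$ contain an old cap.
\end{lemma}

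\begin{proof}
Call $A_i$ \emph{closed} if $C_i$ contains no old cap. Suppose that all annuli are closed, with at most one exception, which we denote by $A_0$.

Let $A$ be a closed annulus with faces $f,f'$, joining $x$ to $y$. Its chamber has only two caps, so the third sides of $f$ and $f'$ are also paired by a sector. They lie on an edge $u\in R$. The two faces thus form a one-vertex torus, and their corners form a closed path
\begin{equation}\label{eq:hexagon}
\alpha,\ \beta,\ \mu,\ \bar\alpha,\ \bar\beta,\ \bar\mu,\ \alpha
\end{equation}
in $L$. Here $\alpha,\beta,\mu$ are ends of $x,y,u$ respectively, the corners belong alternately to $f$ and $f'$, and $\alpha\beta$ is the tip of $f$.

If $x=y$, then $\beta=\bar\alpha$, and the corners $\beta\mu$ and $\mu\bar\alpha$ contradict Lemma~\ref{lem:cycles}(1). So $x\neq y$, and \eqref{eq:hexagon} is an embedded hexagon. The sectors of the chamber provide an open \emph{strip} in $L$ along one side of this hexagon. The strip meets no end of an edge in $R'$ and no corner of an $R'$--face. Strips of different annuli are disjoint.

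Suppose that a second closed annulus $B$ also contains $x$. Join $\alpha$ to $\bar\alpha$ by an arc in the strip of $A$ and by an arc in the strip of $B$. The result is a simple closed curve $\delta$ in the sphere $L$, which separates $\{\beta,\mu\}$ from $\{\bar\beta,\bar\mu\}$. A third closed annulus containing $y$ would provide an arc from $\beta$ to $\bar\beta$ disjoint from $\delta$. Hence:
\begin{equation}\label{eq:private}
\begin{gathered}
\text{if distinct closed annuli $A,B$ contain $x$, and $A$ joins $x$ to $y$,}\\
\text{then no third closed annulus contains $y$.}
\end{gathered}
\end{equation}
We now distinguish three cases.

\medskip
\emph{Case 1: There is no closed annulus.} Then $A_0$ is the only annulus, and by \eqref{eq:even} it joins an edge $x$ to itself. The ring of $x$ has two sectors and two runs. The run pointing to one end of $x$ leads from one face of $A_0$ to the other, and neither face occurs in its interior. This contradicts Lemma~\ref{lem:cycles}(2).

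\medskip
\emph{Case 2: A closed annulus $A$ and some other annulus $B$ join the same two edges $x,y$.} Use the notation of \eqref{eq:hexagon} for $A$. Suppose first that the tips of $B$ are $\alpha\beta$ and $\bar\alpha\bar\beta$. By Lemma~\ref{lem:cycles}(1), the faces of $B$ are then $f$ and $f'$. So the rings of $x$ and $y$ consist only of sectors of $A$ and $B$, and $\sigma=\{x,y\}$ is not capped, a contradiction.

Hence $B$ has a face $h$ with tip $\bar\alpha\beta$. Apply Lemma~\ref{lem:cycles}(1) at $\beta$ to the cycle $\beta,\mu,\bar\alpha$, whose corners belong to $f',f,h$. The path $\beta,\alpha,\bar\mu,\bar\beta$ shows that, in the ring at $\beta$, the face $f$ and the sector of $A$ lie on the same side of the cycle as $\bar\beta$. The other arc leads from $f'$, which points to $\bar\beta$, to $h$, which points to $\beta$. So it contains a sector, and hence two distinct tetrahedra by \eqref{eq:sector}. The lemma allows only one.

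\medskip
\emph{Case 3: There is a closed annulus, but Case 2 does not occur.} Let $A$ be a closed annulus. By \eqref{eq:private}, one of the two edges it joins, say $y$, lies in no other closed annulus. By \eqref{eq:even}, $A_0$ exists and joins $y$ to an edge $z\ne y$. Since we are not in Case 2, $z$ is not the other edge $x$ joined by $A$.

By \eqref{eq:even}, $x$ lies in a second annulus $B$, which must be closed. By \eqref{eq:private}, the edge to which $B$ joins $x$ lies in no other closed annulus. It therefore lies in $A_0$, and so it is $z$. The same reasoning applies to any further annulus containing $x$, which would put us in Case 2. Thus $A$, $B$ and $A_0$ join $x,y,z$ in a triangle, and the rings of $x$ and $y$ have exactly two sectors each. No two of these annuli share a face, so the runs in these rings are non-empty.

Keep the notation \eqref{eq:hexagon} for $A$. Let $g,g'$ be the faces of $B$, and let
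$$\alpha,\ \gamma,\ \nu,\ \bar\alpha,\ \bar\gamma,\ \bar\nu,\ \alpha$$
be its hexagon. Here $\alpha\gamma$ is the tip of $g$, $\gamma$ is an end of $z$, and $\nu$ is an end of an edge $v\in R$.

The corners $\alpha\beta$ and $\alpha\gamma$ bound the run pointing to $\alpha$. So $\beta,\mu,\gamma,\nu$ lie on one side of $\delta$, and their opposite ends lie on the other side. This has two consequences. First, the face $h$ of $A_0$ whose tip contains $\beta$ has tip $\beta\gamma$, because a corner $\beta\bar\gamma$ would cross $\delta$. Second, $\nu\neq\bar\mu$. We also have $\nu\ne\mu$, by Lemma~\ref{lem:cycles}(1) applied to the corners $\mu\bar\alpha$ of $f$ and $\nu\bar\alpha$ of $g$. Hence $u\neq v$.

Apply Lemma~\ref{lem:cycles}(1) at $\alpha$ to the cycle $\alpha,\beta,\gamma$, whose corners belong to $f,h,g$. The strip of $A$ shows that the sector of $A$ lies on the same side of this cycle as $\bar\alpha$. The run pointing to $\alpha$ is the arc on the other side, so it meets only one tetrahedron $t$. The three ends at the apex of a cap are distinct by (F2), so $t$ occurs only once in the run. Its faces at this leg are $f$ and $g$. At the other end of the leg, $t$ therefore contributes the triangle $\bar\alpha,\mu,\nu$ to $L$, and $\mu\nu$ is a corner of the base of $t$.

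Finally, consider the cycle
$$\beta,\ \mu,\ \nu,\ \gamma.$$
It passes through ends of the four distinct edges $y,u,v,z$. Its corners belong to four distinct faces, namely $f'$, the base of $t$, $g'$ and $h$. As in Case 2, the path $\beta,\alpha,\bar\mu,\bar\beta$ shows that, in the ring at $\beta$, the sector of $A$ lies on the same side of the cycle as $\bar\beta$. The other arc leads from $f'$ through a non-empty run and then through the sector of $A_0$ to $h$. It meets an old cap and two new caps, so three distinct tetrahedra. Lemma~\ref{lem:cycles}(1) allows only two.
\end{proof}

\begin{proposition}\label{pro:step}
Suppose that $R$ is saturated, that there is an $R$--face, and that $R$ does not contain all edges. Then there is an edge $e\notin R$ for which $\Phi(R')\ge\Phi(R)+3$.
\end{proposition}

\begin{proof}
Let $C$ be a chamber of $R$. It contains a cap. If the proposition fails, then the legs of every cap in $C$ lie in a thin sheet. Among all such sheets $\sigma$, and all chambers of $R\cup\sigma$ in $C$ that contain a cap of $R$, choose a pair $(\sigma,C_1)$ for which $C_1$ has the fewest tetrahedra. Such a pair exists by Lemma~\ref{lem:two}.

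Let $t$ be a cap of $R$ in $C_1$, and let $\sigma'$ be the sheet containing its legs. Then $\sigma'$ is thin and disjoint from $\sigma$. Its bands are not $(R\cup\sigma)$--faces, so the rings of all its edges lie in $C_1$.

We claim that all tetrahedra of $C$ outside $C_1$ lie in one chamber of $R\cup\sigma'$. No face with a side in $\sigma$ is an $(R\cup\sigma')$--face, and the edges of $\sigma$ are connected by bands. So the rings of the edges of $\sigma$ lie in one chamber of $R\cup\sigma'$. These rings include all tetrahedra of $C$ that are full for $R\cup\sigma$. They also meet every other chamber of $R\cup\sigma$ in $C$, and those chambers are not cut by $\sigma'$. This proves the claim.

Hence all but at most one of the chambers of $R\cup\sigma'$ in $C$ are contained in $C_1\setminus\{t\}$. By Lemma~\ref{lem:two}, one of the chambers contained in $C_1\setminus\{t\}$ has a cap of $R$. This contradicts the choice of $(\sigma,C_1)$.
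\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma~\ref{lem:seeds}, it suffices to find $n$ edges with $T\ge 3n-3$ such that $\sat{e_1,\dots,e_n}$ contains all edges. Write $R_i=\sat{e_1,\dots,e_i}$.

Suppose first that some face has two sides on the same edge, and let $e_1$ be that edge. The face is an $R_1$--face, so Lemma~\ref{lem:count} gives $\Phi(R_1)\ge\Phi(\emptyset)+2=0$. Choose $e_2,e_3,\dots$ using Proposition~\ref{pro:step}, until $R_n$ contains all edges. Then
$$T=\Phi(R_n)\ge 3(n-1).$$

Now suppose that every face has three distinct sides. In this case we count edges. Let $e_1,e_2$ be two sides of a face, so that $|R_2|\ge 3$. For $i\ge 3$, let $e_i$ be a leg of a cap of $R_{i-1}$, and continue until $R_n$ contains all edges. The legs of a cap are distinct and lie in one sheet, so each of these steps adds at least three edges. Hence
$$T+1\ge 3+3(n-2),$$
and it remains to find one more edge.

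Assume that every tetrahedron has six distinct edges. If $n=2$, then $|R_2|\ge 6$ and we are done. Otherwise, the tetrahedra that are not full for $R_{n-1}$ cannot all be caps, since their triangles at the apexes would form a closed proper subsurface of $L$. So one of them has at least four edges outside $R_{n-1}$, and the last step adds at least four edges.

Assume instead that some tetrahedron $t$ has a repeated edge. The repetition is on a pair of opposite edges. Choose $e_1,e_2$ to be sides of a face of $t$. This face and one further edge of $t$ lie in $R_2$, so $t$ is full for $R_2$. If $|R_2|\ge 4$ we are done, so suppose that $|R_2|=3$.

Let $K$ be the subcomplex consisting of the edges in $R_2$, the $a$ faces that are $R_2$--faces, and the $b$ full tetrahedra. Gluing two faces of $t$ to each other would create a face with a repeated side, so $a\ge 4$. Moreover $2b\le a$, with equality only if $K=M$. If $K\neq M$, then
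$$\chi(K)=1-3+a-b>\tfrac a2-2\ge 0,$$
so the frontier of a regular neighbourhood of $K$ contains a sphere. This frontier is a normal surface that misses the edges in $R_2$, so the sphere is not the vertex link. This contradicts (F1). Hence $K=M$, there are three edges, and $T=2$. The only closed, orientable, irreducible manifold of complexity two and Heegaard genus greater than one is $S^3/Q_8$ \cite{Mat1990}, which was excluded.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:seifert}]
The manifold $M(k,e)$ is irreducible. Its fundamental group is generated by a regular fibre $h$ and by elements $x_1,\dots,x_k$. The relations say that $h$ is central, that $x_i^2h=1$, and that $x_1\cdots x_k$ is a certain power of $h$. Hence $H_1(M(k,e);\Z_2)$ has dimension $k-1$, and $g(M(k,e))\ge k-1\ge 3$. Theorem~\ref{thm:main} gives
$$c(M(k,e))\ge 3\,g(M(k,e))-3\ge 3k-6.$$
When $|e|\le\frac k2-1$, the upper bound of \cite{MP-geom} is $3k-6$; a triangulation of this size is described in the subsection below. So both inequalities are equalities.
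\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:extremal}]
We have $\dim H_1(M;\Z_2)\le\operatorname{rank}\pi_1(M)\le g(M)$. By Theorem~\ref{thm:main}, $g(M)\le\lfloor n/3\rfloor+1$, and this also holds for $S^3/Q_8$ because $n\ge 3$. If $3\le n\le 5$, all three numbers equal two for $S^3/Q_8$. If $n\ge 6$, put $k=\lfloor n/3\rfloor+2$. Then $M(k,\frac k2-1)$ has complexity $3k-6\le n$, and all three numbers equal $k-1$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{The prism triangulations of $M(k,e)$}

The following construction is the one of Martelli and Petronio \cite{MP-geom}, expressed with triangulations rather than spines.

For a triangle $\Delta$, triangulate $\Delta\times S^1$ by cutting a prism into three tetrahedra and gluing its top to its bottom. The fibre over each vertex of $\Delta$ is a single edge, which represents the regular fibre $h$. The annulus over each side consists of two faces, and is crossed by two edges of the form $x$ and $xh$. Regard the average of these two edges as a rational section over the side. The three sections add up to $\frac12h$ or $-\frac12h$ around $\partial\Delta$, and the sign changes when the triangulation is replaced by its mirror image.

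Divide a $k$--gon into $k-2$ triangles, take one such block over each triangle, and glue the blocks along the annuli over the diagonals, preserving the fibres. The gluings match the rational sections. For each of the $k$ remaining annuli, identify its two boundary circles and fold the resulting torus along $h$. The fold identifies $xh$ with $x^{-1}$. It is therefore a Dehn filling along $x^2h$, which is twice the rational section, and it creates an exceptional fibre of order two.

The result is a triangulation of $M(k,e)$ with $3k-6$ tetrahedra, where $e$ is a sum of $k-2$ freely chosen terms $\pm\frac12$. This gives every $e\in\frac k2+\Z$ with $|e|\le\frac k2-1$. By Corollary~\ref{cor:seifert}, all of these triangulations are minimal when $k\ge 4$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
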